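\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}
\newtheorem{rmk}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\SYT}{SYT}

\begin{document}

\title{Modified Macdonald polynomials and tableau statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct statistics on standard Young tableaux whose generating function is the Kostka polynomial $K_{\nu,\lambda}(q,t)$, for every $\lambda$ and every $\nu$ not containing $(3,3,2)$. For almost all $\lambda$ the construction covers every $\nu$ not containing $(3,3,3)$. The proof is elementary and rests on a reading order that depends on the letters already read.
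\end{abstract}

\maketitle

\section{Introduction}

\subsection{Monomial expansions}

Let $H_\lambda(x;q,t)$ be the modified Macdonald polynomial, normalized as the image of the integral form $J_\lambda(x;q,t)$ under $p_k\mapsto p_k/(1-t^k)$. It has the two expansions
\begin{align}\label{eq:expansions}
H_\lambda(x;q,t)=\sum_\mu \mathcal P_{\lambda,\mu}(q,t)\,m_\mu(x)=\sum_\nu K_{\nu,\lambda}(q,t)\,s_\nu(x).
\end{align}
The main theorem of Garbali and Wheeler \cite{GW} is a positive formula for $\mathcal P_{\lambda,\mu}(q,t)$, derived from an integrable lattice model. An earlier formula, in terms of fillings of $\lambda$, is due to Haglund, Haiman and Loehr \cite{HHL}. Jin and Lin \cite{JL} have since recovered the former from statistics on fillings, together with several variants.

The Schur coefficients carry finer information. Each $\mathcal P_{\lambda,\mu}$ is a nonnegative combination of them, but inverting this relation introduces signs. A positive formula for $K_{\nu,\lambda}(q,t)$ is the further problem singled out in \cite{GW}.

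\subsection{Schur expansions}

Haiman \cite{Hai} proved by geometric means that $K_{\nu,\lambda}(q,t)\in\mathbb N[q,t]$. Since $K_{\nu,\lambda}(1,1)$ counts the set $\SYT(\nu)$ of standard tableaux of shape $\nu$, one expects two statistics on $\SYT(\nu)$ to account for it. No positive rule is known in general; see \cite{CO,KO} for recent discussion.

The known rules are of two kinds. Those of the first kind allow any $\nu$ but restrict $\lambda$. They treat hooks \cite{Ste}, two columns \cite{Fis,HHL}, the shapes $(3,2^a,1^b)$ and $(4,2^a,1^b)$ \cite{Zab}, the case $\lambda_2\leq2$ \cite{Ass}, and three columns \cite{Bla}. Those of the second kind allow any $\lambda$ but require $\nu$ to be a hook \cite[VI.8]{Mac} or close to one, such as $(a,2,1^b)$; see \cite{GR}, and \cite{BF} for the approach through noncommutative Schur functions. For the related LLT polynomials \cite{LLT} there are rules for further special families, for example \cite{HNY,Tom}. To our knowledge, no positive rule valid for all $\lambda$ was available even when $\nu$ is a general two-row shape.

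\subsection{Positive formulae for $K_{\nu,\lambda}(q,t)$}

In Section \ref{sec:construction} we attach to a standard tableau $T$ a filling $\sigma_T$ of $\lambda$, by inserting the letters of a word of $T$ one at a time. Let $\maj$ and $\inv$ be the statistics of \cite{HHL}, recalled in Section \ref{ssec:reduction}.

\begin{thm}[Theorem \ref{thm:K} below]\label{thm:intro}
Let $|\nu|=|\lambda|$, and suppose that either
\begin{enumerate}
\item[(a)] $\nu\not\supseteq(3,3,2)$, with $\lambda$ arbitrary; or
\item[(b)] $\nu\not\supseteq(3,3,3)$ and $\lambda_1>\lambda_3$.
\end{enumerate}
Then
\begin{align}\label{eq:main}
K_{\nu,\lambda}(q,t)=\sum_{T\in\SYT(\nu)}q^{\maj(\sigma_T)}\,t^{\,n(\lambda)-\inv(\sigma_T)}.
\end{align}
\end{thm}

Case (a) consists of all shapes $(a,b,1^c)$ and their conjugates. In particular it contains every shape with two rows or two columns. Case (b) concerns all shapes whose Durfee square has side at most two. By the duality $K_{\nu,\lambda}(q,t)=K_{\nu',\lambda'}(t,q)$ \cite[VI.8]{Mac}, we also obtain a formula in case (b) when $\lambda'_1>\lambda'_3$.

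The condition on $\lambda$ in (b) is mild. If $p(d)$ is the number of partitions of $d$, then $p(d-1)$ of them have $\lambda_1>\lambda_2$, and $p(d-1)/p(d)\to1$. Moreover, one of the two conditions holds whenever $\lambda\not\supseteq(3,3,3)$.

The construction also gives a positive formula for
\begin{align}\label{eq:product-intro}
\langle H_\lambda,\ s_{\nu^1}s_{\nu^2}\cdots s_{\nu^N}\rangle,
\qquad \nu^k\not\supseteq(3,3,2)\ \text{ for all } k,
\end{align}
where $\langle\,,\rangle$ is the Hall inner product (Theorem \ref{thm:product}). The coefficients $\mathcal P_{\lambda,\mu}=\langle H_\lambda,h_\mu\rangle$ computed in \cite{GW} are the case in which every $\nu^k$ is a single row. Allowing single columns as well gives the monomial coefficients of the two-alphabet polynomials $W_\lambda$ of that paper. Our formulae are sums over tableaux, rather than sums of products of Gaussian binomials.

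\subsection{Adaptive reading orders}

The classical Littlewood--Richardson rule can be proved by reading a word until it first fails to be a ballot word, and then using the symmetry of the unread part; see for instance \cite{RS}. For the fillings of \cite{HHL} this breaks down, because the letters already read interact with the unread ones.

Our main observation is that, for two letters, this interaction can be kept under control if each letter decides which cell is read next. It is then described by a single moving threshold, and it vanishes whenever equally many $1$'s and $2$'s have been read. When all cells attack one another, the resulting order is a variant of Foata's bijection \cite{Foa} on binary words. The other ingredients are known: the super fillings of \cite{HHL}, the device used there of changing the parity of a single letter, and the factorization theorem of Berele and Regev \cite{BR}. We use neither Haiman's theorem nor the Schur positivity of LLT polynomials.

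\subsection{Outline}

Section \ref{sec:G} introduces a family of symmetric functions containing $H_\lambda$. Section \ref{sec:pointer} treats the case of two letters. In Section \ref{sec:construction} we define $\sigma_T$, state the theorems and work out an example. The proofs are in Section \ref{sec:proof}, and Section \ref{sec:limits} records what remains open.

\section{The polynomials $G_D$}\label{sec:G}

\subsection{Notation}

Young diagrams are drawn in the English convention. For a cell $u=(i,j)$ of $\lambda$ we write $a(u)=\lambda_i-j$ and $l(u)=\lambda'_j-i$, and we set $n(\lambda)=\sum_i(i-1)\lambda_i$.

An \emph{alphabet} is a totally ordered set in which each letter is declared even or odd. We write $a\prec b$ if $a<b$, or if $a=b$ is odd. Even letters $i$ carry variables $x_i$, and odd letters $\bar\imath$ carry variables $y_i$. Most of the paper takes place in the alphabet
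\begin{align}\label{eq:alphabet}
1<2<\bar2<\bar1.
\end{align}

A \emph{diagram} is a finite set $D=\{u_1<\dots<u_d\}$ of real numbers, called \emph{sites}. Let $\tau$ and $z_u$, $u\in D$, be indeterminates. For sites $u<v$ put
\begin{align}\label{eq:omega}
\omega(u,v)=
\begin{cases}
\tau, & v-u<1,\\
z_u, & v-u=1,\\
1, & v-u>1.
\end{cases}
\end{align}
A \emph{filling} is a map $\sigma$ from $D$ to an alphabet. Its weight is
\begin{align}\label{eq:wt}
\wt(\sigma)=\prod_{\substack{u<v\\ \sigma(u)\prec\sigma(v)}}\omega(u,v).
\end{align}
Let $G_D(x|y)$ be the sum, over all fillings, of $\wt(\sigma)$ times the product of the variables of the letters of $\sigma$. We write $G_D(x)$ when all letters are even. Every subset of $D$ is again a diagram. For disjoint $A,B\subseteq D$ we abbreviate
\[
\omega(A,B)=\prod_{u\in A,\ v\in B,\ u<v}\omega(u,v).
\]
These functions are the weighted Dyck path functions of \cite{CM}, or equivalently the polynomials of filled diagrams of \cite{KLO}.

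\subsection{Symmetry}

The following fact is known \cite{LLT,HHL}. We include a short proof, along the lines of the one in \cite{HHL}.

\begin{lem}\label{lem:sym}
$G_D(x)$ is a symmetric function.
\end{lem}

\begin{proof}
Fix the sites and letters of all entries other than $i$ and $i+1$. This reduces the claim to the alphabet $1<2$. We use induction on $d$, and for fixed $d$ on the number of other sites within distance $1$ of $u=u_1$. If there are none, then $G_D=(x_1+x_2)G_{D\setminus\{u\}}$.

Otherwise let $v$ be the last of them. The pair $(u,v)$ contributes the factor $1+(\omega(u,v)-1)\chi$, where $\chi$ is the indicator of $\sigma(u)=1$, $\sigma(v)=2$. The term $1$ gives $G_{D'}$, where $D'$ is obtained by moving $u$ just to the left of $v-1$. In the other term, each of the $k$ sites between $u$ and $v$ contributes $\tau$ with exactly one of $u$ and $v$, while later sites contribute nothing with either. Hence
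\[
G_D=G_{D'}+(\omega(u,v)-1)\,\tau^k x_1x_2\,G_{D\setminus\{u,v\}},
\]
and both terms are symmetric by induction.
\end{proof}

Define $c_\nu(D)$ by $G_D(x)=\sum_\nu c_\nu(D)s_\nu(x)$. The weight \eqref{eq:wt} depends only on the standardization of $\sigma$. The superization principle \cite[Section 4]{HHL} therefore gives, for any alphabet,
\begin{align}\label{eq:super}
G_D(x|y)=\sum_\nu c_\nu(D)\,s_\nu(x|y),
\end{align}
where $s_\nu(x|y)=\sum_\kappa s_\kappa(x)s_{\nu'/\kappa'}(y)$. We shall use two properties of these functions \cite{BR}. Suppose there are $m$ even and $k$ odd variables. If $\nu_{m+1}>k$, then $s_\nu(x|y)=0$. If $\nu_m\geq k\geq\nu_{m+1}$, then
\begin{align}\label{eq:BR}
s_\nu(x|y)=s_{(\nu_1-k,\dots,\nu_m-k)}(x)\;s_{(\nu'_1-m,\dots,\nu'_k-m)}(y)\prod_{i,j}(x_i+y_j).
\end{align}

\subsection{Reduction to modified Macdonald polynomials}\label{ssec:reduction}

Identify the cell $(i,j)$ of $\lambda$ with the real number $i/(\ell(\lambda)+1)-j$, and call the resulting diagram $D_\lambda$. Its sites, in increasing order, run through the columns of $\lambda$ from right to left, each column being read downwards.

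Two sites $u<v$ are at distance $1$ when $v$ is the left neighbour of $u$ in $\lambda$. They are at distance less than $1$ when $v$ lies below $u$ in the same column, or in the next column to the left and in a strictly higher row. In the latter two cases we say that they \emph{attack}.

Call $u$ a \emph{descent} of $\sigma$ if it has a left neighbour $v$ with $\sigma(u)\prec\sigma(v)$. Put
\begin{align*}
\maj(\sigma)&=\sum_{u\text{ descent}}(a(u)+1),\\
\inv(\sigma)&=\#\{u<v\text{ attacking}:\sigma(u)\prec\sigma(v)\}-\sum_{u\text{ descent}}l(u).
\end{align*}
Under the specialization
\begin{align}\label{eq:spec}
\tau=t^{-1},\qquad z_u=q^{a(u)+1}t^{l(u)},
\end{align}
we have $\wt(\sigma)=q^{\maj(\sigma)}t^{-\inv(\sigma)}$, and the Haglund--Haiman--Loehr formula reads
\begin{align}\label{eq:HHL}
H_\lambda(x;q,t)=t^{n(\lambda)}\,G_{D_\lambda}(x).
\end{align}
This is \cite[Theorem 2.2]{HHL} for the shape $\lambda'$, with the order of the alphabet reversed. To match conventions, use $H_\lambda(x;q,t)=t^{n(\lambda)}\widetilde H_\lambda(x;q,t^{-1})$ and $\widetilde H_\lambda(x;q,t)=\widetilde H_{\lambda'}(x;t,q)$.

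\section{The case of two letters}\label{sec:pointer}

\subsection{The pointer rule}

Let $S$ and $E$ be sets of sites such that every element of $S$ is smaller than every element of $E$. The elements of $S$ are called \emph{seeds}, and each of them holds the letter $1$. Put $r=|S|$.

A word $w$ in the letters $1,2$ is \emph{$r$-admissible} if
\[
\#\{2\text{'s}\}-\#\{1\text{'s}\}<r
\]
in every prefix of $w$, including the empty one. In particular, no word is $0$-admissible.

\begin{defn}[Pointer rule]\label{def:pointer}
Let $w$ be $r$-admissible and of length $|E|$. Its letters are placed in $E$ from first to last, in \emph{rounds}, using the seeds in increasing order. The round with seed $s$ starts with pointer $\gamma=s+1$ and height $h=1$, and repeats the following step.
\begin{itemize}
\item Let $c$ be the largest empty site of $E$ with $c\leq\gamma$. If there is none, let $c$ be the smallest empty site of $E$. Place the next letter of $w$ at $c$.
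\item If this letter is $1$, replace $(\gamma,h)$ by $(c+1,h+1)$. If it is $2$, replace $(\gamma,h)$ by $(c-1,h-1)$.
\end{itemize}
The round ends when $h=0$, and the next round then begins. We denote the resulting filling of $S\cup E$ by $\phi(w)$.
\end{defn}

Admissibility says precisely that the $r$-th round never ends, so $\phi(w)$ is well defined.

\begin{ex}
Take $S=\{0\}$, $E=\{0.6,\,0.9,\,1.5,\,2.8\}$ and $w=1212$. The pointer takes the values $1,\ 1.9,\ 0.5,\ 1.6$, and the sites are filled in the order $0.9,\ 1.5,\ 0.6,\ 2.8$. Read from left to right, $E$ then holds $1122$.
\end{ex}

\subsection{Completed rounds are inert}

\begin{lem}\label{lem:inert}
Suppose that a round has just ended, and let $v\in E$ be empty. Then the total weight of the pairs formed by $v$ with the seed of that round and the sites filled during it is the same whether $v$ receives $1$ or $2$.
\end{lem}

\begin{proof}
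At any stage of the round, and for any empty site $v$, put
\[
\rho(v)=\prod_{u<v,\ \sigma(u)=1}\omega(u,v)\ \Big/\prod_{u>v,\ \sigma(u)=2}\omega(v,u),
\]
where $u$ runs over the seed and the sites filled so far in this round. The numerator is the weight in question when $v$ receives $2$, and the denominator is the weight when $v$ receives $1$. We claim that every empty site $v$ satisfies
\begin{align}\label{eq:invariant}
\rho(v)=\tau\ \text{ if } v<\gamma,\qquad \rho(v)=1\ \text{ if } v>\gamma,\qquad v>\gamma-h.
\end{align}
Nothing is claimed about $\rho(v)$ when $v=\gamma$. At the start of the round, \eqref{eq:invariant} follows from \eqref{eq:omega} and $v>s$.

Assume \eqref{eq:invariant} with $h\geq1$. Let $c$ be the site chosen next and let $v\neq c$ be empty. By the choice of $c$, we have $v<\gamma$ if $v<c$, and $v>\gamma$ if $v>c$. Therefore
\[
\rho(v)=\tau\ \text{ if } v<c,\qquad \rho(v)=1\ \text{ if } v>c.
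\]
We also have $v>c-h$. Indeed, if $c\leq\gamma$ this follows from $v>\gamma-h$, and otherwise $v>c$.

Placing $1$ at $c$ multiplies $\rho(v)$ by $\omega(c,v)$ for $v>c$. Afterwards $\rho(v)=\tau$ for $v<c+1$, and $\rho(v)=1$ for $v>c+1$. Placing $2$ at $c$ divides $\rho(v)$ by $\omega(v,c)$ for $v<c$. Afterwards $\rho(v)=\tau$ for $v<c-1$, and $\rho(v)=1$ for $v>c-1$. In both cases the new value of $\gamma-h$ is the old value of $c-h$. This proves \eqref{eq:invariant}.

When $h=0$, every empty site satisfies $v>\gamma$, and hence $\rho(v)=1$.
\end{proof}

\subsection{Cancellation}

For $a>b\geq0$ define
\[
\Delta^x_{a,b}f=[x_1^ax_2^b]f-[x_1^bx_2^a]f,
\]
and define $\Delta^y_{a,b}$ in the same way. The operator $\Delta^x_{a,b}$ annihilates polynomials that are symmetric in $x_1,x_2$.

\begin{prop}\label{prop:cancel}
Let $F_{S,E}(x_1,x_2)$ be the part of $G_{S\cup E}(x_1,x_2)$ coming from fillings equal to $1$ on $S$. Then
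\begin{align}\label{eq:cancel}
\Delta^x_{a,b}F_{S,E}=\sum_w\wt(\phi(w)),
\end{align}
where $w$ runs over the $r$-admissible words of length $|E|$ with $a-r$ letters $1$ and $b$ letters $2$.
\end{prop}

\begin{proof}
In Definition \ref{def:pointer} the next site depends only on the letters already placed. So the rule can also be used to \emph{read} any filling $\sigma$ counted by $F_{S,E}$. There are two possibilities.

First, all of $E$ may be read before $r$ rounds have ended. Then $\sigma=\phi(w)$ for a unique admissible word $w$. Such a filling has more $1$'s than $2$'s, so it does not contribute to $[x_1^bx_2^a]$. Its contribution to $[x_1^ax_2^b]$ is the one shown in \eqref{eq:cancel}.

Second, the $r$-th round may end, leaving a set $E'\subseteq E$ unread. (If $r=0$, then $E'=E$.) Group these fillings according to the word read up to that moment. The fillings in one group are arbitrary on $E'$. Outside $E'$ they agree, and they contain equally many $1$'s and $2$'s there, seeds included. By Lemma \ref{lem:inert}, applied to each round, the weight of the pairs with exactly one site in $E'$ is constant on the group. The group therefore contributes a constant multiple of $(x_1x_2)^jG_{E'}(x_1,x_2)$ for some $j$. This is symmetric by Lemma \ref{lem:sym}.
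\end{proof}

\begin{rmk}\label{rmk:odd}
Proposition \ref{prop:cancel} also holds for the odd letters $\bar2<\bar1$, with $\bar1,\bar2,\Delta^y$ in place of $1,2,\Delta^x$. Indeed, an odd filling picks up $\omega(u,v)$ from every pair $u<v$ except those with $\sigma(u)=\bar1$ and $\sigma(v)=\bar2$. Up to a constant factor, its weight is thus the weight of the corresponding even filling with $\tau$ and all $z_u$ inverted.
\end{rmk}

\section{Construction of the statistics}\label{sec:construction}

\subsection{The word of a tableau}

We distinguish three types of shape $\nu$, and label the cells $(i,j)$ of $\nu$ by letters of \eqref{eq:alphabet} as follows.
\begin{center}
\begin{tabular}{lll}
type & condition & label of the cell $(i,j)$\\ \hline
I & $\nu_3\leq1$ & $1$ if $i=1$,\quad $2$ if $i=2$,\quad $\bar2$ if $i\geq3$\\
II & $\nu_2\leq2$ & $\bar1$ if $j=1$,\quad $\bar2$ if $j=2$,\quad $2$ if $j\geq3$\\
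III & $\nu_2\geq2\geq\nu_3$ & $1$ if $i=1$,\quad otherwise as in type II
\end{tabular}
\end{center}
A shape has type I or II exactly when $\nu\not\supseteq(3,3,2)$. It has one of the three types exactly when $\nu\not\supseteq(3,3,3)$. If it has several types, we fix one of them.

For $T\in\SYT(\nu)$ let $w(T)=w_1\cdots w_d$, where $w_i$ is the label of the cell containing $i$. The first letter $w_k$ of a word that lies in $\{2,\bar2\}$ is called its \emph{marker}. We call $w_1\cdots w_k$ the \emph{head} and the remaining letters the \emph{tail}. If there is no marker, the whole word is the head. The marker of $w(T)$ comes from the cell $(2,1)$, $(1,2)$ or $(2,2)$, in types I, II and III respectively.

Let $r$ be the number of $1$'s in the head, not counting $w_1$ in type III. Let $\bar r$ be the number of $\bar1$'s in the head.

\begin{lem}\label{lem:words}
Exclude a single row in type I and a single column in type II. Then $T\mapsto w(T)$ is a bijection from $\SYT(\nu)$ to the set of rearrangements of the labels of $\nu$ with the following properties:
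\begin{enumerate}
\item the marker is $2$ in type I and $\bar2$ in types II and III, and $w_1=1$ in type III;
\item in types I and III, the even letters of the tail form an $r$-admissible word;
\item in types II and III, the odd letters of the tail form an $\bar r$-admissible word.
\end{enumerate}
\end{lem}

\begin{proof}
Cells with the same label lie in one row or one column, so they must be filled in order. It remains to express that the filled cells form a partition at every stage. In type III this requires (1), and the head then fills the hook $(r+1,1^{\bar r})$ followed by the cell $(2,2)$. After any prefix of the tail, the first two rows have lengths $r+1+\#1$ and $2+\#2$. The first two columns have lengths $\bar r+1+\#\bar1$ and $2+\#\bar2$. The two inequalities needed are exactly (2) and (3).

In type I the condition on the marker says that $(2,1)$ is filled before $(3,1)$. The first two rows have lengths $r+\#1$ and $1+\#2$, which gives (2). Type II is the transpose of type I.
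\end{proof}

\subsection{The filling $\sigma_T$}

\begin{defn}\label{def:sigma}
Let $D=\{u_1<\dots<u_d\}$ be a diagram, let $|\nu|=d$, and let $T\in\SYT(\nu)$ have word $w$ with head $w_1\cdots w_k$. Put
\begin{align*}
S&=\{u_i: i\leq k,\ w_i=1\}, & E&=\{u_i: i>k,\ w_i\text{ even}\},\\
\bar S&=\{u_i: i\leq k,\ w_i=\bar1\}, & \bar E&=\{u_i: i>k,\ w_i\text{ odd}\},
\end{align*}
except that $u_1$ is removed from $S$ in type III. The filling $\sigma_T$ of $D$ is obtained in three steps.
\begin{itemize}
\item Place $w_i$ at $u_i$ for $i\leq k$.
\item Place the even letters of the tail in $E$ by the pointer rule with seeds $S$.
\item Place the odd letters of the tail in $\bar E$ by the pointer rule with seeds $\bar S$.
\end{itemize}
In type I all odd letters equal $\bar2$, and in type II all even letters equal $2$. No rule is needed to place these.
\end{defn}

\begin{thm}\label{thm:G}
Let $D$ be a diagram with $|\nu|$ sites. Suppose that $\nu$ has type I or II, or that $\nu$ has type III and $u_4>u_1+1$. Then
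\begin{align}\label{eq:G}
c_\nu(D)=\sum_{T\in\SYT(\nu)}\wt(\sigma_T).
\end{align}
\end{thm}

The proof is given in Section \ref{sec:proof}. We first draw the consequences.

\subsection{Modified Macdonald polynomials}

\begin{thm}\label{thm:K}
Let $|\nu|=|\lambda|$. Suppose that $\nu$ has type I or II, or that $\nu$ has type III and $\lambda_1>\lambda_3$. Then \eqref{eq:main} holds, with $\sigma_T$ the filling of $D_\lambda$ given by Definition \ref{def:sigma}.
\end{thm}

\begin{proof}
The first site of $D_\lambda$ is the cell $(1,\lambda_1)$. The other sites within distance $1$ of it are the remaining cells of its column and its left neighbour. If $\lambda_1>\lambda_3$ there are at most two of these, so $u_4>u_1+1$. Now combine \eqref{eq:G} with \eqref{eq:spec} and \eqref{eq:HHL}.
\end{proof}

Next let $\nu^1,\dots,\nu^N$ have type I or II, with total size $|\lambda|$. Choose an ordered set partition $D_\lambda=D_1\sqcup\dots\sqcup D_N$ with $|D_k|=|\nu^k|$, and tableaux $T_k\in\SYT(\nu^k)$. Fill each $D_k$ with $\sigma_{T_k}$, using the $k$-th copy of the alphabet \eqref{eq:alphabet}, and order the copies from first to last. Let $\Sigma_\lambda(\nu^1,\dots,\nu^N)$ be the set of fillings of $\lambda$ obtained in this way.

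\begin{thm}\label{thm:product}
For every $\lambda$ we have
\[
\langle H_\lambda,s_{\nu^1}\cdots s_{\nu^N}\rangle=\sum_{\sigma\in\Sigma_\lambda(\nu^1,\dots,\nu^N)}q^{\maj(\sigma)}\,t^{\,n(\lambda)-\inv(\sigma)}.
\]
\end{thm}

\begin{proof}
The left hand side is the coefficient of $s_{\nu^1}(x^{(1)})\cdots s_{\nu^N}(x^{(N)})$ in $H_\lambda(x^{(1)},\dots,x^{(N)})$. Sorting fillings by the alphabet to which each letter belongs gives
\[
G_D(x^{(1)},\dots,x^{(N)})=\sum_{D=D_1\sqcup\dots\sqcup D_N}\ \prod_{k<l}\omega(D_k,D_l)\prod_kG_{D_k}(x^{(k)}).
\]
Apply Theorem \ref{thm:G} to each $D_k$, and use \eqref{eq:HHL}.
\end{proof}

\begin{rmk}
The $z_u$ in Theorem \ref{thm:G} are independent. The coefficient of a monomial $\prod_{u\in I}z_u$ in $G_D$ is the LLT polynomial of a tuple of ribbons, and every such LLT polynomial arises in this way \cite[Section 3]{HHL}. Its coefficient of $s_\nu$, for $\nu\not\supseteq(3,3,2)$, is thus obtained by keeping those $T$ for which $\sigma_T(u)\prec\sigma_T(u+1)$ holds exactly when $u\in I$. The shuffle theorem \cite{CM} writes $\nabla e_d$ as a positive sum of such polynomials, so we obtain a positive rule for the same Schur coefficients of $\nabla e_d$.
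\end{rmk}

\subsection{Example}

Take $\lambda=(2,2,1)$, so that $n(\lambda)=4$ and
\[
(u_1,\dots,u_5)=\tfrac14(-7,-6,-3,-2,-1).
\]
Write $ij$ for the pair $(u_i,u_j)$. The pairs $12,23,34,35,45$ have weight $t^{-1}$, the pair $13$ has weight $qt$, and the pair $24$ has weight $q$. For $\nu=(3,2)$, regarded as a shape of type I, we find:
\begin{center}
\begin{tabular}{cccc}
$w(T)$ & $\sigma_T(u_1)\cdots\sigma_T(u_5)$ & contributing pairs & $t^4\wt(\sigma_T)$\\ \hline
$11122$ & $11122$ & $24,34,35$ & $qt^2$\\
$11212$ & $11212$ & $13,23,45$ & $qt^3$\\
$11221$ & $11221$ & $13,23,24$ & $q^2t^4$\\
$12112$ & $12121$ & $12,34$ & $t^2$\\
$12121$ & $12112$ & $12,35,45$ & $t$
\end{tabular}
\end{center}
In the fourth line, for instance, the head is $12$ and the only seed is $u_1$. The tail $112$ is placed at $u_3,u_5,u_4$, in this order. Hence
\[
K_{(3,2),(2,2,1)}(q,t)=t+t^2+qt^2+qt^3+q^2t^4.
\]
This agrees with the difference $\mathcal P_{\lambda,(3,2)}-\mathcal P_{\lambda,(4,1)}$ of the coefficients computed for the same $\lambda$ in \cite[Section 4]{GW}.

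\section{Proof of the construction}\label{sec:proof}

The proof of Theorem \ref{thm:G} has two stages. We first express $c_\nu(D)$ through the operators $\Delta^x$ and $\Delta^y$. We then evaluate these operators by Proposition \ref{prop:cancel}.

\subsection{Marked fillings}

We apply the words \emph{marker}, \emph{head} and \emph{tail} to a filling by reading it from $u_1$ to $u_d$.

\begin{lem}\label{lem:flip}
Changing the marker from $2$ to $\bar2$ does not change the weight of a filling.
\end{lem}

\begin{proof}
The letters before the marker are $1$ or $\bar1$, and each of these compares in the same way with $2$ and with $\bar2$. For a letter $b$ after the marker, each of the relations $2\prec b$ and $\bar2\prec b$ holds exactly when $b$ is odd.
\end{proof}

Define polynomials $P^{\rm I}_D$, $P^{\rm II}_D$ and $P^{\rm III}_D$ by restricting the sum defining $G_D(x|y)$ as follows.
\begin{itemize}
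\item For $P^{\rm I}_D$, take fillings in $\{1,2,\bar2\}$ with marker $2$.
\item For $P^{\rm II}_D$, take fillings in $\{2,\bar2,\bar1\}$ with marker $\bar2$.
\item For $P^{\rm III}_D$, take fillings in $\{1,2,\bar2,\bar1\}$ with marker $\bar2$ and $\sigma(u_1)=1$.
\end{itemize}
In all three cases the variable of the marker is omitted from the monomial. In $P^{\rm III}_D$ the variable of $u_1$ is omitted as well.

\begin{prop}\label{prop:extract}
Let $|\nu|=d$, and exclude a single row in type I and a single column in type II. According to the type of $\nu$, we have
\begin{align}
c_\nu(D)&=\Delta^x_{\nu_1,\nu_2-1}\,[y_2^{\nu'_1-2}]\,P^{\rm I}_D,\label{eq:exI}\\
c_\nu(D)&=\Delta^y_{\nu'_1,\nu'_2-1}\,[x_2^{\nu_1-2}]\,P^{\rm II}_D,\label{eq:exII}\\
c_\nu(D)&=\Delta^x_{\nu_1-1,\nu_2-2}\,\Delta^y_{\nu'_1-1,\nu'_2-2}\,P^{\rm III}_D.\label{eq:exIII}
\end{align}
No condition on $D$ is needed here.
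\end{prop}

\begin{proof}
\emph{Types I and II.} By Lemma \ref{lem:flip},
\[
G_D(x_1,x_2|y_2)=x_1^d+(x_2+y_2)P^{\rm I}_D.
\]
Also $c_{(d)}(D)=1$ and $s_{(d)}(x_1,x_2|y_2)=x_1^d+(x_2+y_2)h_{d-1}(x_1,x_2)$. Substituting these into \eqref{eq:super} and using \eqref{eq:BR}, we obtain
\[
P^{\rm I}_D=h_{d-1}(x_1,x_2)+\sum_{\kappa:\ \kappa_2\geq1\geq\kappa_3}c_\kappa(D)\,(x_1+y_2)\,y_2^{\kappa'_1-2}\,s_{(\kappa_1-1,\kappa_2-1)}(x_1,x_2).
\]
Subtract from this the same expression with $x_1$ and $x_2$ exchanged. The result is
\[
\sum_\kappa c_\kappa(D)\,y_2^{\kappa'_1-2}\left(x_1^{\kappa_1}x_2^{\kappa_2-1}-x_1^{\kappa_2-1}x_2^{\kappa_1}\right),
\]
which proves \eqref{eq:exI}. The proof of \eqref{eq:exII} is identical after exchanging $x$ with $y$ and conjugating all shapes. It starts from
\[
G_D(x_2|y_1,y_2)=c_{(1^d)}(D)\,y_1^d+(x_2+y_2)P^{\rm II}_D.
\]

\emph{Type III.} We first remove one row of $\nu$ by the usual straightening argument. Work with even letters $1<\dots<M$, where $M\geq d$. Put $\delta=(M-1,\dots,1,0)$, let $\mathsf A$ denote antisymmetrization in $x_1,\dots,x_M$, and write $a_\alpha=\mathsf A(x^\alpha)$. Let $G^{(b)}$ be the part of $G_D(x)$ with $\sigma(u_1)=b$.

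For $b\geq2$, the site $u_1$ contributes no weight with any later site holding $b-1$ or $b$. By Lemma \ref{lem:sym}, $G^{(b)}/x_b$ is then symmetric in $x_{b-1},x_b$. Hence so is $x^\delta G^{(b)}$, which is therefore annihilated by $\mathsf A$. It follows that $a_\delta G_D=\mathsf A(x^\delta G^{(1)})$. Recording the set $A$ of sites that hold $1$, we have
\[
G^{(1)}=\sum_{j\geq0}x_1^{j+1}L_j(x_2,\dots,x_M),\qquad
L_j=\sum_{\substack{u_1\in A\subseteq D\\ |A|=j+1}}\omega(A,D\setminus A)\,G_{D\setminus A}.
\]
Now $\mathsf A\big(x^\delta x_1^{j+1}s_\kappa(x_2,\dots,x_M)\big)=a_{(j+1,\kappa)+\delta}$. This is a nonzero multiple of $a_{\nu+\delta}$ exactly when, for some $i$,
\[
j=\nu_i-i,\qquad \kappa=(\nu_1+1,\dots,\nu_{i-1}+1,\nu_{i+1},\nu_{i+2},\dots),
\]
and the multiple is then $(-1)^{i-1}$. Since $j\geq0$ and $\nu_3\leq2$, only $i=1,2$ occur. Thus
\begin{align}\label{eq:two-terms}
c_\nu(D)=\langle L_{\nu_1-1},s_{(\nu_2,\nu_3,\dots)}\rangle-\langle L_{\nu_2-2},s_{(\nu_1+1,\nu_3,\dots)}\rangle.
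\end{align}
Both shapes on the right have type II, and in both the first two columns have lengths $\nu'_1-1$ and $\nu'_2-1$. Apply \eqref{eq:exII} to each $G_{D\setminus A}$, and note that
\[
P^{\rm III}_D=\sum_{u_1\in A\subseteq D}x_1^{|A|-1}\,\omega(A,D\setminus A)\,P^{\rm II}_{D\setminus A}.
\]
The two terms of \eqref{eq:two-terms} become the coefficients of $x_1^{\nu_1-1}x_2^{\nu_2-2}$ and of $x_1^{\nu_2-2}x_2^{\nu_1-1}$ in $\Delta^y_{\nu'_1-1,\nu'_2-2}P^{\rm III}_D$. This is \eqref{eq:exIII}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:G}}

For a single row of type I or a single column of type II, the filling $\sigma_T$ is constant. In these cases \eqref{eq:G} follows from \eqref{eq:super} in one variable, so we exclude them.

Sort the fillings counted by $P^{\rm I}_D$, $P^{\rm II}_D$ or $P^{\rm III}_D$ into \emph{classes}. Two fillings are in the same class if they have the same head, and their letters have the same parity at every site of the tail. A class determines sets $S,\bar S,E,\bar E$ as in Definition \ref{def:sigma}. Within a class, the following pairs have constant weight:
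\begin{itemize}
\item pairs inside the head;
\item pairs with one even and one odd letter, since every even letter is smaller than every odd letter;
\item pairs formed by the marker and a site of the tail, by the proof of Lemma \ref{lem:flip}.
\end{itemize}
Every other pair lies inside $S\cup E$ or inside $\bar S\cup\bar E$, with one exception: in type III there are also the pairs $(u_1,v)$ with $v\in E$.

\emph{Types I and II.} In type I the odd letters are all $\bar2$. A class therefore contributes $C\,y_2^{|\bar E|}F_{S,E}(x_1,x_2)$, where $C$ is a monomial in $\tau$ and the $z_u$. We apply \eqref{eq:exI} and Proposition \ref{prop:cancel}. What remains is the sum of the weights of those fillings in the class that have the same content as the labels of $\nu$, and whose restriction to $S\cup E$ is $\phi(w)$ for an admissible word $w$. By Lemma \ref{lem:words}, as the class varies these are exactly the fillings $\sigma_T$, each occurring once. Type II follows in the same way from \eqref{eq:exII} and Remark \ref{rmk:odd}.

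\emph{Type III.} Write $\bar F_{\bar S,\bar E}(y_1,y_2)$ for the odd analogue of $F_{S,E}$. Each class contributes a polynomial in $x_1,x_2$ multiplied by $\bar F_{\bar S,\bar E}(y_1,y_2)$.

If $\bar S$ is empty, the second factor is symmetric, and $\Delta^y$ annihilates the class. No $\sigma_T$ lies in such a class, by Lemma \ref{lem:words}.

If $\bar S$ is not empty, the head contains at least three sites: $u_1$, an element of $\bar S$, and the marker. Every $v\in E$ then satisfies $v\geq u_4>u_1+1$, so the exceptional pairs have weight $1$. The class therefore contributes
\[
C\,F_{S,E}(x_1,x_2)\,\bar F_{\bar S,\bar E}(y_1,y_2).
\]
Apply \eqref{eq:exIII}, using Proposition \ref{prop:cancel} for the first factor and Remark \ref{rmk:odd} for the second. What remains are the fillings with the content of $\nu$ in which both the even and the odd letters of the tail come from admissible words under the pointer rule. By Lemma \ref{lem:words} these are the fillings $\sigma_T$, each occurring once. This completes the proof. \qed

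\section{The remaining shapes}\label{sec:limits}

We have not obtained a rule for all pairs $(\nu,\lambda)$. Theorem \ref{thm:K} and duality leave two cases untreated:
\begin{itemize}
\item $\nu\supseteq(3,3,3)$;
\item $\nu\supseteq(3,3,2)$ together with $\lambda_1=\lambda_3$ and $\lambda'_1=\lambda'_3$.
\end{itemize}
Neither occurs when $|\lambda|\leq8$.

The condition $u_4>u_1+1$ cannot simply be dropped from Theorem \ref{thm:G}. For four sites at mutual distance less than $1$, the type III rule for $\nu=(2,2)$ gives $\tau^3+\tau^4$, whereas $c_{(2,2)}=\tau^2+\tau^4$. Formula \eqref{eq:exIII} remains valid for every diagram, so what is missing in the second case is a way to cancel its negative terms.

For three long rows our argument meets a different difficulty. The pairs of letters $(1,2)$ and $(2,3)$ each have a pointer, and the two pointers generally visit the letters $2$ in different orders. We do not know how to reconcile them.

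\end{document}
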